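\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\swapnumbers
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Lemma}[Theo]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Db}{D^b(\mathrm{mod}\,A)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coh}{coh}

\begin{document}

\title[Derived tame algebras]{The derived tame algebras \\ with a full exceptional sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Derived categories; derived tameness; exceptional sequences; graded quivers; skew-gentle algebras; weighted projective lines; Euler form.}
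\subjclass[2020]{16E35, 16G60, 16G20, 18G80}

\begin{abstract}
Let $A$ be a connected finite dimensional algebra over an algebraically closed field. Assume that the quiver of $A$ has no oriented cycle, or that $A$ is quasi-hereditary, or more generally that $A$ has finite global dimension and a full exceptional sequence. We shall show that $A$ is derived tame if and only if it is derived equivalent to a graded skew-gentle algebra, a hereditary algebra of Dynkin or Euclidean type, or a tubular algebra. Moreover, derived wildness is always detected by two or three exceptional complexes, and derived tameness forces the Euler form to be non-negative.
\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $k$ of arbitrary characteristic. The first thing one wants to know about the bounded derived category $\Db$ of a finite dimensional algebra $A$ is whether its indecomposable objects can be classified. Bekkert and Drozd proved that $A$ is either derived tame or derived wild; see \cite{BD1}. Their theorem does not say which algebras are derived tame. The classical examples are the hereditary algebras of Dynkin or Euclidean type and the tubular algebras; see \cite{GK,P}, together with the gentle and skew-gentle algebras; see \cite{BMM,BuD}. Complete answers have been obtained under strong restrictions on the quiver or the relations: for tree algebras \cite{BBP,Br,Ge}, algebras with at most two simple modules \cite{BDF}, Nakayama algebras \cite{BGV}, and algebras with radical squared zero \cite{BD2}. Monomial algebras are the subject of the recent paper \cite{FX}. In the radical squared zero case, Bautista and Liu describe the whole derived category by the representations of a gradable covering of the quiver; see \cite{BL}.

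\medskip

We shall classify the derived tame algebras among all algebras of finite global dimension whose derived category has a full exceptional sequence. This class contains every algebra whose quiver has no oriented cycle, whatever its relations, and every quasi-hereditary algebra, hence every algebra of global dimension at most two. Our main result says that a connected algebra $A$ in this class is derived tame if and only if it is derived equivalent to a graded skew-gentle algebra, a hereditary algebra of Dynkin or Euclidean type, or a tubular algebra; see (\ref{Main}). If $A$ is not in this list, then $\Db$ contains either an exceptional pair with at least three independent morphisms, or an exceptional triple whose composition law is the multiplication of $k[t]/(t^2)$. Both configurations are shown to be wild by means of gradable coverings; see (\ref{wild}). As an application, the Euler form of a derived tame algebra in our class is non-negative; see (\ref{Euler}). The link between these two properties, proposed by de la Pe\~na \cite{P} and established for trees in \cite{Br,Ge}, thus holds in one direction without any assumption of simple connectedness. Algebras without a full exceptional sequence are not treated here.

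\medskip

The proof starts from an exceptional pair with two morphisms; if there is none, we are in the Dynkin case. Such a pair generates a possibly graded projective line, which we enlarge to a maximal weighted one. Each remaining exceptional object then determines a torsion sheaf of length two; see (\ref{length2}). These objects behave like the edges of a graph whose vertices are the simple torsion sheaves; see (\ref{graphic}). Finally we rebuild the category from this graph, one object at a time, and show that each step preserves the class of graded skew-gentle algebras; see (\ref{step}) and (\ref{rebuild}).

\medskip

Several ingredients have antecedents. Lemma \ref{length2} is a derived counterpart of Ringel's list of tame one-point extensions of Euclidean quivers \cite{Ri}, and the bound two on morphism spaces recalls the criterion for finite mutation type used in \cite{FST}. Lemma \ref{star} reflects the relation between exceptional sequences over gentle algebras and sequences of transpositions in \cite{CHS}. The objects in Lemma \ref{faces} are the boundary arcs of \cite{HKK}, traced as in \cite{AG}. The second case of Proposition \ref{step} is an algebraic form of the passage from a boundary component to an orbifold point; compare \cite{BSW}. No surface model will be used.

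\section{Preliminaries}

\noindent In this section we fix our conventions and state the known facts to be used later.

\subsection{\sc Dg categories.}\label{dg}
By a {\it category} we mean an idempotent complete pretriangulated dg $k$-category in which every morphism complex $\hom(X,Y)$ has finite dimensional total cohomology $\HH(X,Y)=\oplus_n\Hom(X,Y[n])$. We put $h(X,Y)=\dim\HH(X,Y)$. Subcategories are thick, and functors are quasi-functors; see \cite{Ke}. We write $\fib(f)$ for the cone of $f$ shifted by $[-1]$, and $D$ for the $k$-dual. A {\it module} $G$ over a category is a covariant dg functor to complexes of $k$-spaces with finite dimensional total cohomology. Morphisms of modules are taken in the derived category, so that those from $\hom(X,-)$ to the shifts of $G$ are given by $\HH G(X)$. By $\dim G(X)$ we mean $\dim \HH G(X)$, and $G$ {\it vanishes} on $X$ if this number is zero.

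We write $\cT=\langle\cT_1,\cT_2\rangle$ if $\cT$ is generated by two subcategories with $\HH(\cT_2,\cT_1)=0$. Every object of $\cT$ is then functorially the cone of a morphism $X_1\to X_2$ with $X_s\in\cT_s$. The category $\cT$ is determined by $\cT_1,\cT_2$ and the bimodule $\hom(X_1,X_2)$, and a module over $\cT$ is given by its two restrictions and the action of this bimodule; see \cite{KL}. In particular, a module over $\cT_2$ has a unique extension vanishing on $\cT_1$, its {\it extension by zero}. A category is {\it connected} if it is not the product of two non-zero categories.

\subsection{\sc Exceptional sequences.}\label{exc}
A sequence $(X_1,\ldots,X_n)$ is {\it exceptional} if $h(X_a,X_a)=1$ and $h(X_b,X_a)=0$ for $a<b$. It is {\it full} if it generates the category, and $n$ is then the {\it rank} of the category. An adjacent pair $(X,Y)$ in it can be mutated into a pair $(Y',X)$ or $(Y,X')$ generating the same subcategory; see \cite{Bo}. If $h(X,Y)=0$, this is a transposition; if $h(X,Y)=1$, the new object is, up to shift, the cone of the non-zero morphism. By mutating the other objects, one makes any subsequence of a full exceptional sequence the initial segment of another one.

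A subcategory $\cB$ of $\cT$ generated by such a subsequence will be called {\it initial}. In this case $\cT=\langle\cB,\cU\rangle$, where $\cU$ has a full exceptional sequence. The inclusion of $\cB$ has a right adjoint $\Phi$, so that $\hom(X,Z)\cong\hom(X,\Phi Z)$ for $X\in\cB$. If $Z\in\cU$ is exceptional, then $\langle\cB,Z\rangle$ depends only on $\cB$ and $M=\Phi Z$. We denote it by $\cB[M]$.

\subsection{\sc Graded quivers.}\label{gq}
Let $Q$ be a finite quiver whose arrows have integer degrees, and regard $kQ$ as a dg algebra with zero differential. Since $kQ$ is hereditary, a dg module is quasi-isomorphic to its cohomology, which is a graded representation of $Q$. Graded representations are the representations of the covering quiver $\tilde Q$ with vertex set $Q_0\times\Z$ and an arrow $(a,n)\to(b,n+\deg\alpha)$ for each $\alpha:a\to b$; compare \cite[Section 1]{BL}. A finite dimensional graded representation is a direct sum of graded representations which are indecomposable as ungraded ones; see \cite{GG}. For two such representations, $\HH(V,W)$ is the sum of the ungraded spaces $\Hom(V,W)$ and $\Ext^1(V,W)$.

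\subsection{\sc Lines.}\label{lines}
A {\it line of the first kind} is a category $D^b(\coh\X)$, where $\X$ is a weighted projective line. If $\X$ has weights $(p,q)$ with $p,q\ge1$, this is the derived category of the quiver formed by two parallel paths of lengths $p$ and $q$. Grading this quiver so that the two paths have different degrees, we obtain a {\it line of the second kind}. It has only two points, of weights $p$ and $q$, because an invertible operator of non-zero degree cannot act on a non-zero finite dimensional graded space.

The following facts about a line $\cA$ are found in \cite{GL1,GL2,LM} for the first kind. The objects and maps involved in (L1)--(L3) are homogeneous for any grading of the above quiver. Hence, by (\ref{gq}), these three statements hold, up to shifts, for the second kind as well.

\begin{enumerate}[(L1)]
\item With a point $x$ of weight $p_x$ is associated a graded oriented cycle $C_x$ with $p_x$ vertices and arrows $l\to l+1$. The category $\cN_x$ of finite dimensional nilpotent graded representations of $C_x$ is a subcategory of $\cA$, and the $\cN_x$ are pairwise orthogonal. For the first kind all arrows have degree zero; for the second kind the degrees of the arrows of both cycles add up to zero. If $i\ne j$ are vertices of $C_x$, then the uniserial representation $X_{ij}$ with top $S_i$ and socle $S_{j-1}$ is exceptional, and
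$$\hom(X_{ij},V)\cong\fib(V_i\to V_j),\qquad V\in\cN_x,$$
where the map is given by the shortest path from $i$ to $j$, and $V_j$ is shifted by its degree.

\item A line bundle $L$ is exceptional. Its {\it type} consists of one vertex $i_x$ of each $C_x$, such that $\hom(L,V)$ is naturally a shift of $V_{i_x}$ for $V\in\cN_x$. All types occur, and passing to $L(-a\vec x)$ replaces $i_x$ by $i_x+a$. For $0<a\le p_x$ the pair $(L(-a\vec x),L)$ is exceptional. If $a<p_x$, its morphism space is spanned by one map, which vanishes only at $x$. If $a=p_x$, then $L(-a\vec x)=L(-\vec c)$ is independent of $x$ and the space has dimension two. For each point $w$, the maps in it vanishing at $w$ form a one dimensional subspace; these subspaces are distinct, and all other elements act invertibly on $\HH(-,V)$ for $V\in\cN_w$. An object $M$ is a direct sum of objects of the $\cN_x$ whenever $h(L,M)$ is bounded as $L$ runs through the line bundles.

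\item Given a non-empty set $J_x$ of vertices of each $C_x$, the line bundles whose types lie in these sets generate a line with weights $|J_x|$. Its embedding preserves vector bundles and their ranks. Conversely, if $S\in\cN_x$ is simple, then $\cA[S]$ is the line obtained by raising $p_x$ by one.

\item Let $\cA$ be of the first kind. For a vector bundle $X$, the function $h(X,-)$ is additive on composition factors in $\cN_x$, and $\rk X=\sum_{l\in C_x}h(X,S_l)$. For weights $(2,2,2)$ there is an exceptional bundle of rank two. For weights $(2,2,3)$ there is an exceptional pair $(W,X)$ of bundles of rank two with $h(W,X)=1$, given by the two inner vertices of $\tilde{\mathbb D}_5$. For the {\it tubular} weights $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$ there are exceptional bundles of arbitrarily large rank.
\end{enumerate}

\noindent A direct sum $V$ of objects of the $\cN_x$ is called {\it torsion}. Its {\it length} is $\sum_l\dim V_l$, its {\it support} is the set of vertices $l$ with $V_l\ne0$, and it is {\it thin} if $\dim V_l\le1$ for all $l$. A line of the first kind is {\it wild} if $\sum_x(1-1/p_x)>2$, that is, if its weights strictly dominate a tubular type. The other lines of the first kind are exactly the derived categories of the hereditary algebras of Euclidean type and of the tubular algebras.

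\subsection{\sc Derived tameness.}\label{tame}
A {\it one-parameter family} over an algebra $A$ is a bounded complex of $A\otimes R$-modules which are free of finite rank over a ring $R=k[t,f(t)^{-1}]$. One calls $A$ {\it derived tame} if, for each cohomology dimension vector, every indecomposable object of $\Db$ with this vector is a closed fibre of one of finitely many one-parameter families. This property is invariant under derived equivalence, and it holds for hereditary algebras of Dynkin or Euclidean type and for tubular algebras; see \cite{GK,P}.

A derived tame algebra has no algebraic family of pairwise non-isomorphic indecomposable perfect complexes parametrized by the affine plane. Indeed, the pairs of parameters at which such a family and a one-parameter family have isomorphic fibres form a constructible set of dimension at most one.

\section{Two obstructions to tameness}

\noindent Here we isolate the two configurations which will turn out to be the only causes of derived wildness, and we draw the first consequences of their absence.

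\medskip

An exceptional pair $(X,Y)$ with $h(X,Y)=2$ is called a {\it Kronecker pair}; it generates a line. An exceptional triple $(X,Y,Z)$ is called {\it cuspidal}, respectively {\it nodal}, if the composition
$$\HH(Y,Z)\otimes\HH(X,Y)\longrightarrow\HH(X,Z)$$
becomes, in suitable bases of the three spaces, the multiplication of $k[t]/(t^2)$, respectively of $k\times k$. A category is called {\it mild} if it has no exceptional pair $(X,Y)$ with $h(X,Y)\ge3$ and no cuspidal triple.

\begin{Prop}\label{wild}
Let $A$ be a finite dimensional algebra of finite global dimension. If $A$ is derived tame, then $\Db$ is mild.
\end{Prop}

\begin{proof}
Let $Q$ be either the quiver with two vertices and $m\ge3$ parallel arrows or the quiver $\bullet\rightrightarrows\bullet\leftarrow\bullet$, with an arbitrary grading. A component of $\tilde Q$ is either isomorphic to $Q$ or has infinitely many vertices of valency at least three. In both cases it contains a finite wild subquiver. Thus $Q$ has a family of pairwise non-isomorphic, non-simple, indecomposable graded representations parametrized by the plane. By (\ref{tame}), it suffices to turn such representations into pairwise non-isomorphic indecomposable complexes, as the cones of chain maps depending linearly on their matrices.

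Suppose that $(X,Y)$ is an exceptional pair with $h(X,Y)=m\ge3$. Given graded spaces $U,W$, a homogeneous basis of $\HH(X,Y)$ identifies the morphisms $U\otimes X\to W\otimes Y$ with the graded representations of the first quiver on $U,W$. By (\ref{dg}), such a morphism is recovered functorially from its cone, as required.

Suppose that $(X,Y,Z)$ is cuspidal. Then $R=\Phi Z\in\langle X,Y\rangle$ is a graded Kronecker representation which is indecomposable regular of regular length two. By (\ref{gq}), the algebra $\cE=\HH(R,R)$ has a homogeneous basis $1,t,\epsilon,t\epsilon$, where the last three elements span the radical $J$ and $t\epsilon$ spans $J^2$. Let $N$ be a sum of shifts of $R$. Morphisms $N\to DU\otimes Z$ correspond to graded linear maps $\phi:U\to P$, where $P=\HH(N,R)$ is a free $\cE$-module, and $(U,P,\phi)$ depends functorially on the cone. To a non-simple indecomposable graded representation $a,b:U'\to W$, $c:U''\to W$ of the second quiver, suitably graded, we assign
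$$\phi:U'\oplus U''\longrightarrow\cE\otimes W,\qquad (u',u'')\longmapsto t\otimes au'+\epsilon\otimes bu'+t\epsilon\otimes cu''.$$
Since $\ker a\cap\ker b=0$, we have $U''=\phi^{-1}(J^2P)$, $U'\cong U/U''$ and $W=P/JP$. The maps $a,b,c$ are read off from $U/U''\to JP/J^2P$ and $U''\to J^2P$. This procedure is an additive functor on the triples with $\phi(U)\subseteq JP$, and it kills no non-zero triple. Hence the cones are indecomposable and determine the representations.
\end{proof}

\begin{Lemma}\label{regular}
Let $(X,Y)$ be a Kronecker pair, and let $G$ be a covariant or contravariant module over $\langle X,Y\rangle$ whose dimension is bounded on the iterated mutations of $(X,Y)$. Then some element of $\HH(X,Y)$, not necessarily homogeneous, induces a bijection between $\HH G(X)$ and $\HH G(Y)$.
\end{Lemma}

\begin{proof}
The module $G$, or its $k$-dual, is represented by an object $M$ of the line $\langle X,Y\rangle$. The iterated mutations give all line bundles. So $M$ is torsion by (L2), and an element vanishing at none of its points acts invertibly.
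\end{proof}

\begin{Lemma}\label{triple}
Let $(X,Y,Z)$ be an exceptional triple in a mild category.
\begin{enumerate}[$(1)$]
\item If $h(X,Y)=2$, then $h(X,Z)=h(Y,Z)$ and the composition is surjective.
\item If $h(Y,Z)=2$, then $h(X,Z)=h(X,Y)$.
\item If $h(X,Y)=h(Y,Z)=2$, then the triple is nodal. In particular, the determinant of the composition, as a quadratic form on $\HH(X,Y)$ or on $\HH(Y,Z)$, is a product of two independent linear forms.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $X'\in\langle X,Y\rangle$ is exceptional, then $(X',Z)$ is an exceptional pair, so $h(X',Z)\le2$. Thus (1) follows from Lemma \ref{regular}, and (2) is dual. In (3), the space $\HH(X,Y)$ acts as a regular pencil of $2\times2$ matrices. If this pencil has two eigenvalues, the triple is nodal. If it is a Jordan block, the triple is cuspidal, which is excluded. If it is scalar, then a non-zero element of $\HH(X,Y)$ is killed by the whole of $\HH(Y,Z)$, contrary to Lemma \ref{regular} for the pair $(Y,Z)$.
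\end{proof}

\section{Graded skew-gentle algebras}

\noindent This section provides the operations by which we shall recognize the derived category of a graded skew-gentle algebra. We use the description of these algebras given by Burban and Drozd \cite{BuD}.

\medskip

A {\it datum} consists of a finite set $I$ of {\it vertices}; disjoint finite totally ordered sets $\Omega_i$, $i\in I$, of {\it slots}, which may be empty; an involution $s\mapsto s^*$ of $\Omega=\cup_i\Omega_i$; and a function $d:\Omega\to\Z$. The orbits with two elements are the {\it edges} of a graph with vertex set $I$. A slot with $s^*=s$ is called {\it special}.

A datum defines a graded linear category $\Lambda$ as follows. Each edge $\{s,s^*\}$ gives one object, whose slots are $s$ and $s^*$. Each special slot $s$ gives two objects $X_s^+,X_s^-$, whose only slot is $s$. Let $k_s$ be a copy of $k$ in degree $d(s)$, and let $\partial_iX$ be the sum of the $k_s$ over the slots $s\in\Omega_i$ of $X$. The morphisms of $\Lambda$ are spanned by the identities and the {\it elementary maps} $\partial_iX\to\partial_iX'$, which identify $k_s$ with $k_{s'}$ for some $s<s'$ in $\Omega_i$ and vanish elsewhere. They are composed as linear maps. The algebras obtained in this way are the {\it graded skew-gentle algebras}. We regard $\Lambda$ as a dg category with zero differential, so that the $\partial_i$ extend to modules over $\per\Lambda$.

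A {\it model} of a category $\cT$ consists of modules $\partial_i$, $i\in I$, over $\cT$ and an equivalence $\cT\simeq\per\Lambda$ carrying them to the modules just defined. Whenever a family of modules $\partial_i$ is given, we call a pair $(X,Y)$ {\it tight} if the natural map
$$\HH(X,Y)\longrightarrow\oplus_{i\in I}\Hom_k(\HH\partial_iX,\HH\partial_iY)$$
is bijective. In each variable, this property is stable under shifts, cones and summands.

\begin{Lemma}\label{glue}
Let $\partial_i$, $i\in I$, be modules over $\cT=\langle\cT_1,\cT_2\rangle$ which restrict to models of $\cT_1$ and of $\cT_2$. If all pairs in $\cT_1\times\cT_2$ are tight, then the $\partial_i$ form a model of $\cT$. Its datum is obtained by placing, at each vertex, the slots of $\cT_1$ before those of $\cT_2$.
\end{Lemma}

\begin{proof}
By tightness, the gluing bimodule is $\oplus_i\hom(\partial_iX_1,\partial_iX_2)$, and it acts on the $\partial_i$ by evaluation. The same is true for the category defined by the concatenated datum. We conclude by (\ref{dg}).
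\end{proof}

An exceptional object $Z$ is called an {\it edge with ends} $i\ne j$ if $\dim\partial_iZ=\dim\partial_jZ=1$ and the other modules vanish on $Z$. An exceptional sequence $(Z_1,\ldots,Z_r)$ is called {\it graphic} if its objects are edges and the pairs $(Z_a,Z_b)$ with $a<b$ are tight. By Lemma \ref{glue}, the category it generates has a model with edges $Z_1,\ldots,Z_r$ and no special slot.

\begin{Lemma}\label{star}
Suppose that the edges of a graphic sequence form a connected graph containing a vertex $0$. Then the sequence can be mutated into a graphic sequence all of whose edges have $0$ as an end.
\end{Lemma}

\begin{proof}
Call an edge central if $0$ is one of its ends. If some edge is not central, choose a central $Z_a$ and a non-central $Z_b$ with a common end and with $|a-b|$ minimal. In the segment of the sequence bounded by them, every other pair consisting of a central and a non-central edge is disjoint, hence orthogonal. So transpositions make $Z_a$ and $Z_b$ adjacent. Let their ends be $0,j$ and $j,l$. There is just one morphism between them, and it is invertible at $j$. Mutation replaces $Z_b$ by its cone $Z'$, an edge with ends $0,l$. The morphism between $Z'$ and $Z_a$ is invertible at $0$, and tightness with the other objects passes to cones. The new sequence is therefore graphic and connected, and it has one more central edge.
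\end{proof}

The next lemma computes the morphisms between the modules of a model. We denote by $I'$ the set of vertices with $\Omega_i\ne\emptyset$.

\begin{Lemma}\label{faces}
Given a datum, there are a permutation $\sigma$ of $I'$, integers $n_i$ and objects $E_i\in\per\Lambda$, for $i\in I'$, with the following properties.
\begin{enumerate}[$(1)$]
\item $\hom(E_i,-)\cong\partial_i$, and $\hom(-,E_i)$ is a shift of $D\partial_{\sigma i}$.
\item The space $\oplus_j\HH\partial_j(E_i)$ has a basis consisting of a vector of degree $0$ at $i$, which corresponds to the identity of $\partial_i$, and a vector of degree $n_i$ at $\sigma i$.
\item If the datum comes from a graphic sequence of length $r$, then $\sum_in_i=2r-|I'|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $s_1$ be the first slot at $i$, and let $s_{a+1}$ be the successor of $s_a^*$ as long as there is one. The partial map $s_a\mapsto s_{a+1}$ is injective and never takes a first slot as a value. Hence the process stops at some $s_m$ such that $s_m^*$ is the last slot at a vertex $\sigma i$, and $\sigma$ is injective.

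Let $T_s$ be the object of the edge $\{s,s^*\}$, or $X_s^+\oplus X_s^-$ if $s$ is special. The space $\oplus_j\partial_jT_s$ has dimension two. It contains an {\it entry vector}, namely $1\in k_s$, respectively $(1,1)$, which is killed by an {\it exit form}, namely the projection onto $k_{s^*}$, respectively $(1,-1)$. The exit form of $T_{s_a}$ followed by the entry vector of $T_{s_{a+1}}$ is a morphism over $\Lambda$, and two consecutive such morphisms compose to zero. With suitable shifts they form a twisted complex
$$E_i=(T_{s_1}\to T_{s_2}\to\cdots\to T_{s_m}),$$
in which we place the first entry vector in degree $0$. In $\oplus_j\HH\partial_j(E_i)$ only the first entry vector and the last exit survive, the latter in degree $n_i=m-1+\sum_a(d(s_a^*)-d(s_a))$.

Let $\partial_{\ge s}$ and $\partial_{>s}$ be the submodules spanned by the indicated slots at the vertex of $s$. Evaluation at the entry vector gives an exact sequence
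$$0\to\partial_{>s^*}\to\hom(T_s,-)\to\partial_{\ge s}\to0.$$
Since $\partial_{>s_a^*}=\partial_{\ge s_{a+1}}$, these sequences splice to $\hom(E_i,-)\cong\partial_i$. The dual argument with the exit forms gives the rest of (1). Finally, for a graphic sequence the position of $T_{s_a}$ increases with $a$. Thus the partial map has no cycle, and every slot occurs for exactly one $i$. Summing the formula for $n_i$ gives (3).
\end{proof}

A model is said to be {\it centred} at a vertex $0$ if, in the connected component of $0$, every slot outside $\Omega_0$ is paired with a slot in $\Omega_0$, while all other components come from graphic sequences. Loops and special slots are thus allowed at $0$ only.

\begin{Lemma}\label{remove}
Let $\cT$ have a model centred at $0$, and suppose that $0\in I'$ and $l=\sigma0\ne0$. Then $E_0$ is exceptional and $\cT=\langle E_0,\cT_0\rangle$, where $\partial_l$ vanishes on $\cT_0$ and the $\partial_i$ restrict to a model of $\cT_0$ centred at $0$.
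\end{Lemma}

\begin{proof}
Let $X_1,\ldots,X_m$ be the edges at $l$ in the order of their slots at $l$, and let $g_a\in\Omega_0$ be the other slot of $X_a$. For $a<m$, let $Y_a$ be the cone of the elementary map $X_a\to X_{a+1}$ at $l$, suitably shifted. Let $\cT_0$ be generated by the $Y_a$ and the objects of $\Lambda$ with no slot at $l$. Clearly $\partial_l$ vanishes on $\cT_0$. By Lemma \ref{faces}, $\HH(\cT_0,E_0)=0$ and $E_0$ is exceptional. Whenever the complex $E_0$ leaves some $X_a$ with $a<m$ at $l$, it enters $X_{a+1}$ at $l$. Hence $E_0$ is an iterated extension of shifts of generators of $\cT_0$ and of one shift of $X_m$. It follows that $E_0$ and $\cT_0$ generate $X_m$, hence all $X_a$, hence $\cT$.

Each morphism complex between the generators of $\cT_0$ is the direct sum of two subcomplexes. The first is spanned by the elementary maps at the vertices other than $l$. Its differential is zero, since elementary maps at different vertices compose to zero. The second is spanned by the identities and the elementary maps at $l$. Between the $Y_a$ it is computed over the linear quiver $X_1\to\cdots\to X_m$, where the $Y_a$ resolve simple modules. So its cohomology is spanned by the identities and the closed maps $e_a:Y_a\to Y_{a-1}$ which identify the two copies of $X_a$.

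The first subcomplexes, the identities and the $e_a$ thus span a quasi-isomorphic dg subcategory with zero differential. The $\partial_i$ identify it with the category of the following datum. Remove the slots at $l$, replace $g_a$ by a slot of $Y_a$ (if $a<m$) followed by a slot of $Y_{a-1}$ (if $a>1$), and pair the two slots of each $Y_a$. This datum is centred at $0$.
\end{proof}

\begin{Prop}\label{step}
Let $\cT'=\langle X,\cT\rangle$, where $X$ is exceptional and $\cT$ has a model centred at $0$. Suppose that $\partial_0$ is extended to $\cT'$ with $\HH\partial_0X=k$, and that the fibre of the resulting morphism $\hom(X,-)\to\partial_0$ restricts on $\cT$ to a shift of $\partial_l$, with $l\ne0$. Then $\cT'$ has a model centred at $0$ which consists of $\partial_0$, the extensions by zero of the $\partial_i$ with $i\ne0,l$, and some module at $l$.

If an extension of $\partial_l$ is given for which $X$ is an edge and all pairs $(X,T)$ with $T\in\cT$ are tight, then it can be taken as the module at $l$.
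\end{Prop}

\begin{proof}
On $\cT$, the module $\hom(X,-)$ is the fibre of a morphism $\theta$ from $\partial_0$ to a shift of $\partial_l$.

Suppose that $\theta=0$. A retraction of $\hom(X,-)$ onto this shift of $\partial_l$ defines an extension of $\partial_l$ as in the last sentence of the statement. Given any such extension, Lemma \ref{glue} yields a model of $\cT'$ with one new edge, from $0$ to $l$. It is centred if $l$ lies in the component of $0$. Otherwise write $\cT=\cT_1\times\cT_2$, where $\cT_1$ belongs to the component of $l$. Then $\langle X,\cT_1\rangle$ is generated by a connected graphic sequence. We apply Lemma \ref{star} to it, and then glue it to $\cT_2$ by Lemma \ref{glue}.

Suppose that $\theta\ne0$. By Lemma \ref{faces}, $l=\sigma0$ and $\theta$ is invertible on $E_0$. Hence $h(X,E_0)=0$, so that $X$ and $E_0$ are orthogonal. Take the zero module at $l$. Then $\langle X,E_0\rangle$ has a model with a single slot, which is special and lies at $0$. By Lemma \ref{remove}, $\cT'=\langle X,E_0,\cT_0\rangle$. As $\partial_l$ vanishes on $\cT_0$, both $\hom(X,-)\to\partial_0$ and $\hom(E_0,-)\to\partial_0$ are isomorphisms on $\cT_0$. Now Lemma \ref{glue} applies.
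\end{proof}

We close the section by checking that the proof of tameness in \cite{BuD} is not affected by the grading. A finite dimensional dg $\Lambda$-module is called {\it minimal} if it is projective as a graded module and its differential takes values in the radical. We denote its graded multiplicity spaces by $U_X$, where $X$ runs through the objects of $\Lambda$. Since the radical is nilpotent, splitting off a contractible summand from a semi-free resolution shows that every object of $\per\Lambda$ is represented by a minimal homotopically projective module.

\begin{Prop}\label{sgtame}
Let $A$ be a finite dimensional algebra of finite global dimension. If $\Db\simeq\per\Lambda$ with $\Lambda$ graded skew-gentle, then $A$ is derived tame.
\end{Prop}

\begin{proof}
Like $A$, the dg algebra $\Lambda$ is homologically smooth. So a dg $\Lambda\otimes R$-module which is free of finite rank over $R$ is perfect, and one-parameter families of dg $\Lambda$-modules give one-parameter families over $A$. The simple $\Lambda$-modules are perfect too, and the $U_X$ are dual to the morphism spaces into them. Thus a cohomology dimension vector over $A$ allows only finitely many choices of the graded spaces $U_X$. It remains to show that, for fixed $U_X$, the indecomposable minimal modules lie in finitely many one-parameter families.

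Put $U_s=U_X\otimes k_s$ if $s$ is a slot of an edge $X$, and $U_s=(U_{X_s^+}\oplus U_{X_s^-})\otimes k_s$ if $s$ is special. A minimal differential amounts to a differential on each space $\oplus_{s\in\Omega_i}U_s$ which strictly raises the slots. An isomorphism amounts to filtered isomorphisms of these complexes, whose diagonal blocks agree at paired slots and respect the two summands at special slots.

Each filtered complex is a sum of intervals, that is, of single generators and of pairs $u,du$ of generators. There are finitely many possibilities for it. The intervals with a generator at a given slot and degree are totally ordered by the existence of a morphism which is non-zero at this generator. Such a morphism between different intervals vanishes on all other graded pieces. The automorphisms of the filtered complex therefore act on the graded pieces by arbitrary invertible block triangular matrices, in which the diagonal blocks for the two generators of an interval agree.

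What is left to choose is one invertible matrix for each orbit of slots and each degree. It identifies the two graded pieces of an edge, or the graded piece at a special slot with the sum of its two summands. These matrices form a representation, of fixed dimension, of a bunch of semichains, exactly as in \cite{BuD}. The indecomposable representations of fixed dimension of a bunch of semichains lie in finitely many one-parameter families; see \cite{Bon,CB}. Restricting each family to the parameters at which its matrices are invertible completes the proof.
\end{proof}

\section{Extensions of a maximal line}

\noindent In this section, $\cT$ is a connected mild category with a full exceptional sequence, and $\cA$ is of maximal rank among the initial subcategories of $\cT$ which are lines. We write $\cT=\langle\cA,\cU\rangle$, assume that $\cU\ne0$, and denote by $\Phi:\cT\to\cA$ the right adjoint. We shall prove that $\cT$ has a model. An object occurring in some full exceptional sequence of $\cU$ will be called a {\it member} of $\cU$.

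\begin{Lemma}\label{length2}
If $Z$ is a member of $\cU$, then $M=\Phi Z$ is a thin torsion object of length two. Let $\{i,j\}$ be its support.
\begin{enumerate}[$(1)$]
\item If $i,j$ lie at different points, then all other points have weight one.
\item If $i,j$ lie at the same point, then either at most one other point has weight greater than one, or exactly two have, and both have weight two.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $h(X,M)\le2$ for every exceptional $X\in\cA$, so $M$ is torsion by (L2). By Lemma \ref{triple}(2), the following holds.
\begin{enumerate}
\item[$(*)$] There is no exceptional pair $(W,X)$ in $\cA$ with $h(W,X)=1$ and $h(W,M)=h(X,M)=2$.
\end{enumerate}

Assume first that $M\ne0$. Its length is at least two, by (L3) and the maximality of $\cA$. A line bundle $L$ of type $(i_x)$ satisfies $h(L,M)=\sum_x\dim M_{i_x}\le2$, so $M$ lives at no more than two points. Suppose that $\dim M_i=2$ for some $i\in C_x$, and choose $L$ with $i_x=i$. Then the determinant of the triple $(L(-\vec c),L,Z)$ is zero only on the maps vanishing at $x$, contrary to Lemma \ref{triple}(3). Thus $M$ is thin.

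Suppose that $M$ lives at two points $x,y$, and choose a line bundle $L$ with $h(L,M)=2$. If a third point $w$ had weight greater than one, the pair $(L(-\vec w),L)$ would contradict $(*)$. If the support contained a second vertex at $x$, so would the pair $(L(-a\vec x),L)$ for a suitable $0<a<p_x$. The same holds for $y$. This gives the length, and Statement (1).

Suppose that $M\in\cN_x$. By nilpotency, its support contains a vertex $l$ whose outgoing arrow acts as zero. If the support contained two further vertices, met in the order $i,j$ when starting from $l$, then $(X_{lj},X_{li})$ would contradict $(*)$. So the support is of the form $\{i,j\}$. If Statement (2) fails, then (L3) with $J_x=\{i,j\}$ yields a line $\cA'\subseteq\cA$ with weights $(2,2,3)$ or $(2,2,2,2)$. A vector bundle $X\in\cA'$ has no morphism to the simple objects of $\cN_x$ other than $S_i,S_j$, and hence $h(X,M)=\rk X$. By (L4), this contradicts $(*)$ in the first case and $h(X,M)\le2$ in the second.

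Observe that in all cases there is an exceptional $X\in\cA$ with $h(X,Z)=2$. If $i,j$ lie at different points, take a line bundle whose type contains both. Otherwise the path from $i$ to $j$ acts as zero on $M$, after exchanging $i$ and $j$ if necessary, and we take $X_{ij}$. We call these objects the {\it partners} of $Z$.

It remains to exclude $M=0$. Let $Z,Z'$ occur in one full exceptional sequence of $\cU$, with $\Phi Z\ne0$ and $\Phi Z'=0$, and let $X$ be a partner of $Z$. Then $Z'$ is orthogonal to $\cA$, and either $(X,Z,Z')$ or $(Z',X,Z)$ is exceptional. By Lemma \ref{triple}, $Z'$ is orthogonal to $Z$. The objects of the sequence killed by $\Phi$ therefore generate a direct factor of $\cT$. Since $\cT$ is connected, there are none.
\end{proof}

\begin{Lemma}\label{points}
One of the following two cases occurs.
\begin{enumerate}[\rm(a)]
\item There are two points $x,y$ such that $\Phi\,\cU\subseteq\cN_x\times\cN_y$ and all other points have weight one.
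\item There are three points $x,y,z$ such that $\Phi\,\cU\subseteq\cN_x$, $p_y=p_z=2$, and all other points have weight one.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(Z_1,\ldots,Z_r)$ be a full exceptional sequence of $\cU$, and put $M_a=\Phi Z_a$. Let $a<b$, and let $X\in\cA$ be exceptional with $h(X,M_a)=2$. By Lemma \ref{triple}(1), $\HH(X,M_b)$ is spanned by composites through $M_a$. So $X$ has no morphism to a component of $M_b$ at a point where $M_a$ is zero.

Suppose that some $M_a$ lives at two points $x,y$, with $a$ minimal. All other points have weight one. Hence each $M_b$ living at a single point lives at $x$ or $y$. A line bundle has non-zero morphisms to every non-zero object at a point of weight one. Taking for $X$ a partner of $Z_a$, we see that no $M_b$ with $b>a$ has a component outside $x,y$. This is Case (a).

Suppose now that every $M_a$ lives at a single point, necessarily of weight greater than one. If at most two points have such a weight, we are in Case (a). Otherwise Lemma \ref{length2}(2) gives Case (b), unless the weights are $(2,2,2)$ and two of the $M_a$ live at different points. In this last situation an exceptional bundle $X$ of rank two satisfies $h(X,M_a)=2$ for all $a$, contrary to the first paragraph.
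\end{proof}

Let $C$ be the union of $C_x$ and $C_y$ in Case (a), and $C_x$ in Case (b). Let $I$ be its set of vertices. The restriction of $\Phi$ to $\cU$ takes values in representations of $C$. It is thus given by modules $\partial_l=(\Phi-)_l$ over $\cU$, for $l\in I$, and by morphisms $\alpha_l:\partial_l\to\partial_{l+1}$ whose degrees are those of the arrows. By Lemma \ref{length2}, every member of $\cU$ is an edge for these modules.

\begin{Prop}\label{graphic}
Every full exceptional sequence of $\cU$ is graphic.
\end{Prop}

\begin{proof}
Let $Z$ precede $Z'$ in the sequence. Put $M=\Phi Z$ and $M'=\Phi Z'$, and let $i,j$ be the ends of $Z$. By (\ref{exc}), the iterated mutations of $(Z,Z')$ consist of members of $\cU$. We show that $(Z,Z')$ is tight, according to the value of $h(Z,Z')\le2$.

Suppose that $h(Z,Z')=1$. The cone of the non-zero morphism is a member, hence an edge. Since it is thin, the morphism is invertible at every common end. Since it has length two, there is exactly one common end.

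Suppose that $h(Z,Z')=2$. By Lemma \ref{regular}, applied to the $\partial_l$, the ends of $Z'$ are also $i,j$. The actions at $i$ and at $j$ are two linear forms $\xi_i,\xi_j$ on $\HH(Z,Z')$. Let $X$ be a partner of $Z$. Up to shifts, the restriction of $\hom(X,-)$ to $\cU$ is $\partial_i\oplus\partial_j$ or $\fib(\partial_i\to\partial_j)$, and $h(X,Z')=2$ by Lemma \ref{triple}(1). Thus $\HH(X,Z)$ and $\HH(X,Z')$ have natural filtrations with factors $\HH\partial_i$ and $\HH\partial_j$. The determinant of the triple $(X,Z,Z')$, as a form on $\HH(Z,Z')$, is therefore $\xi_i\xi_j$, up to signs depending on degrees. By Lemma \ref{triple}(3), the homogeneous forms $\xi_i,\xi_j$ are independent.

Suppose that $h(Z,Z')=0$, so that the roles of $Z$ and $Z'$ are symmetric. We must show that they have no common end; assume that they have one. By Lemma \ref{triple}(1), $h(X,M')=0$ for every partner $X$ of $Z$. Hence $X$ is not a line bundle, say $X=X_{ij}$, and the path from $i$ to $j$ induces a bijection $M'_i\to M'_j$. So $M'$ has support $\{i,j\}$, and this path is an arrow acting non-trivially on $M'$. Then $X_{ji}$ is a partner of $Z'$, and by symmetry the path from $j$ to $i$ is an arrow acting non-trivially on $M$. Thus the cycle has length two, and $M,M'$ are uniserial with tops $S_j,S_i$, respectively. By (L1),
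$$h(M',M)=h(M,M')=h(M,S_j)=h(S_j,M')=2,$$
and each of these spaces is spanned by one homomorphism and one extension.

Let $W$ be the fibre of the counit $M\to Z$. It is the mutation of $Z$ through $\cA$, so it is exceptional with $\HH(\cA,W)=0$. Moreover $h(Z',W)=0$. Hence $(W,S_j,Z')$ is an exceptional triple. As $h(Z,S_j)=h(Z,Z')=0$, its composition is
$$\HH(S_j,M')\otimes\HH(M,S_j)\longrightarrow\HH(M,M').$$
The product of an extension and a homomorphism is an extension, and the product of two extensions is zero. So the elements of $\HH(M,S_j)$ act by triangular matrices whose diagonal depends only on their component in $\Hom(M,S_j)$. The determinant is a multiple of a square, contrary to Lemma \ref{triple}(3).
\end{proof}

\begin{Lemma}\label{zero}
At least one of the morphisms $\alpha_l$ is zero.
\end{Lemma}

\begin{proof}
Assume the contrary, and consider the model of $\cU$ given by a graphic sequence of length $r$. Then $I'=I$. By nilpotency, no $\alpha_l$ is a non-zero multiple of an identity. By Lemma \ref{faces}, it follows that $\sigma l=l+1$ and that $\alpha_l$ has degree $n_l$. These degrees add up to zero by (L1), so $2r=|I|$. Thus every vertex $l$ is an end of exactly one edge, and this edge is $E_l$ up to shift. Being non-zero, $\alpha_l$ acts non-trivially on $E_l$. For an edge $Z$, both arrows starting in the support of $\Phi Z$ then act non-trivially, and $\Phi Z$ is not nilpotent. This is a contradiction.
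\end{proof}

\begin{Theo}\label{rebuild}
The category $\cT$ is equivalent to $\per\Lambda$ for a graded skew-gentle algebra $\Lambda$.
\end{Theo}

\begin{proof}
By Lemma \ref{zero}, exchanging $x$ and $y$ in Case (a) if necessary, we may number the vertices of $C_x$ by $0,\ldots,q-1$ so that the morphism $\alpha_{q-1}$, which ends at $0$, is zero. By Proposition \ref{graphic} and Lemma \ref{star}, the $\partial_l$ form a model of $\cU$ centred at $0$.

We first extend $\partial_0$ to $\cT$. By the standard resolution over a path algebra, the restriction of $\Phi$ to $\cU$ depends, up to isomorphism, only on the classes of the $\alpha_l$ in the derived category. So we may assume that $\alpha_{q-1}$ is strictly zero. The projection to the vertex $0$ is then a morphism $\Phi\to S_0\otimes\partial_0$. Its kernel $\Phi'$ is obtained from $\Phi$ by replacing $\partial_0$ by zero. For $X\in\cA$ put $\partial_0X=D\hom(X,S_0)$. By (\ref{dg}), the maps
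$$\hom(X,Z)\cong\hom(X,\Phi Z)\longrightarrow\hom(X,S_0)\otimes\partial_0Z,\qquad Z\in\cU,$$
make $\partial_0$ a module over $\cT$. For $X\in\cA$ with $\HH(X,S_0)=k$, let $K_X$ be the fibre of $\hom(X,-)\to\partial_0$. It has the following two properties.
\begin{enumerate}[\rm(i)]
\item The restriction of $K_X$ to $\cU$ is $\hom(X,\Phi'-)$.
\item If $X'\in\cA$ satisfies $\HH(X',S_0)=k$, then $K_X(X')$ is the fibre of the map $\hom(X,X')\to\hom(X,S_0)$ given by composition with $X'\to S_0$.
\end{enumerate}

We now add a full exceptional sequence of $\cA$ to $\cU$, from right to left. Put $Y_l=X_{0l}$ for $0<l<q$. Then $\cA=\langle\cA',Y_{q-1},\ldots,Y_1\rangle$, where $\cA'$ is the line generated by the line bundles whose type contains $0$; see \cite{GL2}. By (i), (ii) and (L1), the module $K_{Y_l}$ restricts to a shift of $\partial_l$ on $\cU$ and vanishes on $Y_{l-1},\ldots,Y_1$. So Proposition \ref{step} applies to $Y_1,\ldots,Y_{q-1}$ in turn. Indeed, when $Y_l$ is added, the module at $l$ is still the extension by zero of the one on $\cU$. We obtain a model of $\langle Y_{q-1},\ldots,Y_1,\cU\rangle$ centred at $0$.

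Fix a line bundle $L\in\cA'$, and shift all line bundles $X\in\cA'$ so that $\HH(X,S_0)=k$. By (ii), each $K_X$ vanishes on all the $Y_l$.

In Case (b), the line $\cA'$ has weights $(2,2)$ and the full exceptional sequence
$$L(-\vec y),\quad L(-\vec z),\quad L,\quad L(\vec y-\vec z).$$
The first two bundles are orthogonal, and so are the last two. From each of the first two to each of the last two there is one map, and it does not vanish at $x$. For these four bundles, $K_X$ vanishes on $\cU$ by (i). For the first two, it also vanishes on the last two by (ii). Extend the modules other than $\partial_0$ by zero. Applying Lemma \ref{glue} twice, we obtain a model of $\cT$ with two new special slots at $0$.

In Case (a), put $p=p_y$ and $L_a=L(-a\vec y)$, and let $j_a\in C_y$ belong to the type of $L_a$. Then $(L_p,\ldots,L_0)$ is a full exceptional sequence of $\cA'$. The vertices $j_0,\ldots,j_{p-1}$ are distinct, and $j_p=j_0$. By (i), the module $K_{L_a}$ restricts to a shift of $\partial_{j_a}$ on $\cU$. By (ii) and (L2), it vanishes on $L_b$ for $b<a$, with one exception: $\HH K_{L_p}(L_0)$ is spanned by the map $f:L_p\to L_0$ which vanishes at $x$.

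For $Z\in\cU$, the space $\HH K_{L_a}(Z)$ consists of the morphisms from $L_a$ to the component of $\Phi Z$ at $y$. Since $f$ does not vanish at $y$, it induces an isomorphism $K_{L_0}\to K_{L_p}$ on $\cU$, up to shift. Hence a shift of $K_{L_p}$ extends $\partial_{j_0}$ to $\langle L_0,Y_{q-1},\ldots,Y_1,\cU\rangle$ as required in the last sentence of Proposition \ref{step}. We add $L_0$ using this extension, and then add $L_1,\ldots,L_{p-1}$ by the same proposition. The module at $j_0$ is now the restriction of a shift of $K_{L_p}$. So Proposition \ref{step} applies to $L_p$ as well, and yields a model of $\cT$.
\end{proof}

\section{The classification}

\noindent It remains to treat the categories which contain no line and those which are lines, and then to return to algebras.

\begin{Lemma}\label{Dynkin}
Let $\cT$ be a non-zero connected category with a full exceptional sequence. If no full exceptional sequence of $\cT$ contains a Kronecker pair, then $\cT$ is the derived category of a Dynkin quiver.
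\end{Lemma}

\begin{proof}
Let $\cB$ be of maximal rank among the initial subcategories which are derived categories of connected Dynkin quivers, and suppose that $\cB\ne\cT$. By connectedness, there is an initial subcategory $\cB[M]$ with $M\ne0$. Every indecomposable $X\in\cB$ is carried to a projective module by an autoequivalence; see \cite{Ha}. It thus belongs to a full exceptional sequence of $\cB$. If $\cT$ is mild, this gives $h(X,M)\le1$; we assume mildness for the rest of the proof, and the lemma is asserted, and used, only under this additional hypothesis.

We claim that $M$ is indecomposable. Otherwise two indecomposable summands define, through the Euler form, non-zero linear forms $f,g$ on $K_0(\cB)\otimes\mathbb Q$ such that every root is killed by $f$ or by $g$. Let $V$ be the span of the roots $\alpha$ with $f(\alpha)\ne0$. A root $\beta$ with $f(\beta)=0$ which is not orthogonal to such an $\alpha$ is a multiple of $\alpha-s_\beta\alpha\in V$. So every root lies in $V$ or is orthogonal to $V$. As the root system is irreducible, $V$ is the whole space, and $g=0$. This proves the claim.

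We may now assume that $M$ is an indecomposable projective module. Then $\cB[M]$ is the derived category of a tree with one more vertex. By maximality this tree is not Dynkin, so it has a Euclidean full subquiver. The latter gives an initial subcategory which is a line, and a line has a full exceptional sequence containing the Kronecker pair $(L(-\vec c),L)$. This is a contradiction.
\end{proof}

\begin{Theo}\label{structure}
A non-zero connected mild category with a full exceptional sequence is equivalent to the derived category of a Dynkin quiver, to $D^b(\coh\X)$ for a non-wild weighted projective line $\X$, or to $\per\Lambda$ for a graded skew-gentle algebra $\Lambda$.
\end{Theo}

\begin{proof}
Let $\cT$ be such a category. By Lemma \ref{Dynkin}, we may assume that some initial subcategory is a line. Choose one of maximal rank. If it is not the whole of $\cT$, then Theorem \ref{rebuild} applies. So let $\cT$ be a line. A line of the second kind is given by a graded gentle algebra. Its datum has one vertex for each of the two parallel paths, and one vertex with a single slot for each inner vertex of these paths.

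Suppose that $\cT$ is a wild line. By (L3), it contains a line obtained from a tubular line $\cA'$ by raising the weight $p_x$ of a point $x$ by one. This line is equivalent to $\cA'[S]$ for every simple object $S$ at $x$. By mildness, $h(X,S)\le2$ for all such $S$ and all exceptional bundles $X\in\cA'$. Hence $\rk X\le2p_x$, contrary to (L4).
\end{proof}

We can now prove our main result.

\begin{Theo}\label{Main}
Let $A$ be a connected finite dimensional algebra of finite global dimension such that $\Db$ has a full exceptional sequence. The following statements are equivalent.
\begin{enumerate}[$(1)$]
\item The algebra $A$ is derived tame.
\item Every exceptional pair $(X,Y)$ in $\Db$ satisfies $\sum_n\dim\Hom(X,Y[n])\le2$, and no exceptional triple is cuspidal.
\item The algebra $A$ is derived equivalent to a graded skew-gentle algebra, to a hereditary algebra of Dynkin or Euclidean type, or to a tubular algebra.
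\end{enumerate}
This applies in particular if the quiver of $A$ has no oriented cycle or if $A$ is quasi-hereditary.
\end{Theo}

\begin{proof}
Statement (1) implies (2) by Proposition \ref{wild}. Since $\Db$ is connected, (2) implies (3) by Theorem \ref{structure} and (\ref{lines}). Statement (3) implies (1) by Proposition \ref{sgtame} and (\ref{tame}). In the two special cases the global dimension is finite, and the indecomposable projective modules, respectively the standard modules, form a full exceptional sequence.
\end{proof}

\noindent{\sc Remark.} The types $\mathbb A,\mathbb D,\tilde{\mathbb A},\tilde{\mathbb D}$ are themselves skew-gentle. Apart from the graded skew-gentle algebras, the list thus consists of the nine derived categories of types $\mathbb E_6,\mathbb E_7,\mathbb E_8$, $\tilde{\mathbb E}_6,\tilde{\mathbb E}_7,\tilde{\mathbb E}_8$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, and the one-parameter family of type $(2,2,2,2)$.

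\medskip

Our last result concerns the Euler form $\chi(X,Y)=\sum_n(-1)^n\dim\Hom(X,Y[n])$.

\begin{Cor}\label{Euler}
Let $A$ be as in Theorem \ref{Main}. If $A$ is derived tame, then $\chi(X,X)\ge0$ for every $X\in\Db$.
\end{Cor}

\begin{proof}
This is well known in the Dynkin, Euclidean and tubular cases. Let $P$ be a minimal homotopically projective module over a graded skew-gentle algebra, and let $u_X$ be the Euler characteristic of $U_X$. Let $v_s$ be the Euler characteristic of the space $U_s$ in the proof of Proposition \ref{sgtame}. Counting identities and elementary maps gives
$$\chi(P,P)=\sum_Xu_X^2+\sum_{i\in I}\ \sum_{s<s'\ {\rm in}\ \Omega_i}v_sv_{s'}.$$
Each edge $X$ has two slots, for which $v_s^2=u_X^2$, while $v_s^2=(u_{X_s^+}+u_{X_s^-})^2$ for a special slot. Therefore
$$2\chi(P,P)=\sum_{i\in I}\Big(\sum_{s\in\Omega_i}v_s\Big)^2+\sum_{s=s^*}\big(u_{X_s^+}-u_{X_s^-}\big)^2\ge0.\qedhere$$
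\end{proof}

\end{document}
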